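# Deterministic Dynamic Predecessor Search in Almost van Emde Boas Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain $n$ integers from a universe of size $U$ under insertions, deletions and predecessor queries. The structure is deterministic, uses $O(n)$ words, and takes $O(\log\log U)+(\log\log n)^{1+o(1)}$ worst-case time per operation. The previous bound, due to Andersson and Thorup, was $O(\log\log n\cdot\log\log U/\log\log\log U)$. For polynomial universes, this lowers the exponent of $\log\log n$ from 2 to the optimal value 1. For $w$-bit keys with $\log w\ge(\log\log n)^{1+\varepsilon}$, a refinement matches the optimal randomized bound up to a constant factor.

## 1. Introduction

The dynamic predecessor problem is to maintain a set $S$ of $n$ integers under insertions, deletions and queries for $\max\{y\in S:y\le x\}$. We use the word RAM with $w$-bit words and the usual operations, including multiplication and division. Logarithms are binary. Put
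$$\lambda=\log w,\qquad \kappa=\max\{16,\lceil\log\log n\rceil\}.$$

### Previous results

With randomized hashing, van Emde Boas trees take linear space and $O(\log\log U)$ time for keys below $U$ [vEB77, Wil83, MN90]. Pătraşcu and Thorup [PT14], building on [PT06, PT07], determined the optimal randomized operation time. For $w$-bit keys and $n\le 2^{w-1}$ it is $\Theta(\mathrm{OPT})$, where
$$\mathrm{OPT}=\min\Big\{1+\frac{\log n}{\log w},\ \frac{\lambda}{\log(2+\lambda/\kappa)}\Big\}.$$
(Their formula has $\log(\log n/\log w)$ in place of $\kappa$. The two agree within a constant factor unless $\lambda>(\log n)^{3/4}$, and then the first term determines the minimum.)

Deterministically, the first term is attained in [PT14]. Otherwise, the best linear-space bound has been that of exponential search trees. It was obtained with amortization in [And96, BF02], and in the worst case by Andersson and Thorup [AT07]:
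$$O\Big(\min\Big\{\sqrt{\frac{\log n}{\log\log n}},\ \log\log n\cdot\frac{\log\log U}{\log\log\log U}\Big\}\Big).$$
Andersson and Thorup remark that their trade-offs are unlikely to be optimal. Removing randomness from dynamic predecessor search without slowing it down is a known open problem; see, for example, [Kop12].

For $U=n^{O(1)}$ the bound above is $O((\log\log n)^2/\log\log\log n)$. A December 2026 paper on lower bounds [CT26] still lists it as the best known even for membership queries.

### New results

Write $\Phi(k)=k\cdot2^{O(\sqrt{\log k\,\log\log k})}=k^{1+o(1)}$.

**Theorem 1.** There is a deterministic dynamic predecessor structure for $w$-bit keys that uses $O(n)$ words and performs every operation in worst-case time
$$O\Big(\frac{\lambda}{\log(2+\lambda/\kappa)}+\Phi(\kappa)\Big).$$

**Corollary 2.** The following hold deterministically and in linear space.

1. For keys below $U$, operations take $O(\log\log U)+(\log\log n)^{1+o(1)}$ time. In particular, dynamic membership and predecessor search in polynomial universes take $(\log\log n)^{1+o(1)}$ time.
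2. Fix $\varepsilon>0$. If $\log w\ge(\log\log n)^{1+\varepsilon}$, the complexity of dynamic predecessor search on $w$-bit keys is $\Theta(\mathrm{OPT})$. Thus randomization does not help.
3. For every $w$, operations take $O(\mathrm{OPT})\cdot(\log\log n)^{o(1)}$ time.

*Proof.* For (1), use words of $\Theta(\log U)$ bits. For (2) and (3), use the faster of Theorem 1 and the deterministic structure of [PT14]. The term $\lambda/\log(2+\lambda/\kappa)$ is always $\Omega(\kappa)$, because $w\ge\log n$. Under the hypothesis of (2) it is $\Omega(\kappa^{1+\varepsilon/2})$. ∎

We do not obtain exactly $O(\log\log n)$ for polynomial universes. Whether the remaining factor $(\log\log n)^{o(1)}$ is necessary stays open.

### Approach and credit

We start from the key idea of the packed string index of Bille, Gørtz and Skjoldjensen [BGS17], which builds on [FG15]. Deterministic hashing is expensive, but it is affordable on the *heavy* nodes of a trie. Hashing a word that stands for many characters then crosses many trie levels in one lookup.

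We apply this idea dynamically, at every scale of heaviness, with weight thresholds that grow doubly exponentially as in [And96]. Two further ingredients are new.

* **A mutual recursion.** A dictionary reduces to searching a shallow trie. That search uses dictionaries of heavy nodes. Heavy nodes appear rarely, so these dictionaries can have slower insertions and hence faster lookups.
* **A speculative binary search.** An exponential search tree runs a full binary search at each of $\kappa$ scales. We run one search with cheap tests and occasionally verify it with a more expensive test. A failed verification discards some work, but it also moves the search to a much lighter node, which pays for the loss.

Binary search on prefix lengths is from [vEB77, Wil83]. Reducing a dynamic dictionary to search on short keys, through static universe reductions for sets of geometrically decreasing size, follows Pagh [Pag00]. Other borrowed tools are credited where they are used.

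## 2. Conventions and tools

We assume that $w$ exceeds a sufficiently large constant. A *base* is a power of two $\tau\ge w$. Addresses and operation counters fit in a word, and thresholds above $2^w$ are treated as infinite.

An insert-only structure has **cost** $c$ if every insertion takes at most $c$ steps and the first $t$ insertions allocate at most $ct$ words. Initialization is part of the first insertion. A *dictionary* stores distinct $w$-bit keys with one-word values and supports insertions and lookups.

An insertion can run *in the background*, a few steps at a time. To allow this, keep two copies of the structure and update them one after the other. Queries use the copy that is not being modified.

Sections 6 and 7 use the following deterministic worst-case results.

* **(T1)** Dynamic predecessor and successor search on $m$ keys takes $O(m)$ space and $O(\log\log m+\log m/\log w)$ time per operation [AT07].
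* **(T2)** A static *fusion node* on $w^{1/6}$ keys can be built in $w^{O(1)}$ time and searched in $O(1)$ time. The most significant set bit of a word can be found in $O(1)$ time [FW93].
* **(T3)** Dynamic predecessor search in a universe of size $m$ takes $O(m)$ space and initialization time, and $O(\log\log m)$ time per operation [vEB77].
* **(T4)** An ordered list of at most $m$ items can be kept in order in an array of $O(m)$ cells. Inserting next to a given item takes $O(\log^2m)$ time and item moves [Wil92].

We also need a standard game [DS87, LO88].

**Lemma 3 (cups).** Start with infinitely many empty cups. In each round, a fullest cup is discarded, and then at most $R$ units are added in total to the remaining cups. At the end of each of the first $2^w$ rounds, every remaining cup holds at most $Rw$.

*Proof.* Let $A_s(p)$ be the average content of the $p$ fullest cups after round $s$. Then $A_s(p)\le A_{s-1}(p+1)+R/p$. Hence $A_s(1)\le R\sum_{p\le s}1/p\le Rw$. ∎

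Discarding may be skipped when all cups are empty. The next lemma is a standard greedy choice of small primes; compare [CL15].

**Lemma 4.** Let $B$ be a set of at most $\tau^r$ keys. Given the first $\tau^2$ primes, in time $O(r\tau^2w(|B|+1))$ we can find primes $p_1,\dots,p_{2r}<\tau^4$ such that the vectors $(x\bmod p_i)_{i\le 2r}$, for $x\in B$, are distinct.

*Proof.* The first $\tau^2$ primes are below $\tau^4$. A nonzero difference of two keys has fewer than $w$ prime divisors. So one of these primes leaves at most a fraction $w/\tau^2\le1/\tau$ of the currently unseparated pairs unseparated. Find it by trying every prime and counting pairs by sorting. Initially there are fewer than $\tau^{2r}$ pairs, so $2r$ choices suffice. ∎

## 3. From dictionaries to tries

A **named trie** with base $\tau$ stores strings of length at most $L\le w$ over the alphabet $[0,\tau^4)$. It is not compacted. Every prefix of an inserted or queried string has a fixed $w$-bit *name*, and different prefixes of the same length have different names.

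* An *update* inserts a string. The weight $\mathrm{wt}(v)$ of a node is the number of updates whose string has $v$ as a prefix.
* A *query* provides constant-time access to the characters and prefix names of a string $X$. It asks for the *locus* of $X$, the deepest node that is a prefix of $X$.

**Lemma 5.** A dictionary for fewer than $\tau^r$ keys can be implemented with one named trie of base $\tau$ and depth $L\le\min\{w,9r^2\}$, with these properties:

* an insertion makes at most $\tau^2$ trie updates, and there are at most $\tau^{r+2}$ trie updates in total;
* apart from the trie, the cost is $O(\tau^5)$;
* a lookup takes one trie query and $O(\log 2r)$ further time.

*Proof.* If $w\le9r^2\log\tau$, write each key in base $\tau$ and name each prefix by its numerical value. Assume from now on that $9r^2\log\tau<w$. In particular, $8r\le\tau$.

*Versions.* Let $x_1,x_2,\dots$ be the keys in order of arrival, and put $\beta_i=\tau^{r-i}$. A *version* is a pair $(i,q)$ with $1\le i\le r$ and $0\le q<\tau^i$. Its parent is $(i-1,\lfloor q/\tau\rfloor)$, where $(0,0)$ is a dummy root. Put
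$$\mathrm{end}(i,q)=\max\{0,(q-1)\beta_i\}.$$
The *block* of a version $V=(i,q)$ consists of the keys $x_s$ with $\mathrm{end}(\mathrm{parent}(V))<s\le\mathrm{end}(V)$. It has at most $2\tau\beta_i$ keys.

After $t$ insertions, the *current* versions are $(i,\lfloor t/\beta_i\rfloor)$ for $i=1,\dots,r$. They form a chain, and their blocks partition $\{x_1,\dots,x_{t-1}\}$.

*Signatures.* Lemma 4 gives each version $V=(i,q)$ primes $p_1,\dots,p_{2r}$ that separate its block. For any word $x$, define the string $\mathrm{sig}_V(x)$ to be $\mathrm{sig}_{\mathrm{parent}(V)}(x)$ followed by the characters
$$q\bmod\tau,\quad x\bmod p_1,\quad\dots,\quad x\bmod p_{2r}.$$
The dummy root has the empty signature. Thus $L=r(2r+1)$. To *process* $V$, we choose its primes and insert $\mathrm{sig}_V(x)$ into the trie for each $x$ in its block. This makes at most $2r\tau^{r+1}\le\tau^{r+2}$ updates in total.

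*Names.* The version digits in a nonempty prefix determine the version $(j,q')$ in whose part the prefix ends. Let $P<\tau^{8r^2}$ be the least common multiple of the primes used in the prefix. Give the prefix the name
$$q'\tau^{8r^2}+(x\bmod P),$$
which is below $\tau^{9r^2}<2^w$. By the Chinese remainder theorem, two prefixes of equal length have equal names exactly when they are equal. Each version stores its primes and its values of $P$. Hence any character or prefix name of a current signature can be computed in constant time.

*Schedule.* The versions $(i,0)$ have empty blocks and are set up at initialization, together with the list of primes. For $q\ge1$, we process $(i,q)$ during the insertions numbered
$$(q-1)\beta_i+1,\ \dots,\ (q-1)\beta_i+\lceil\beta_i/2\rceil.$$
Its block has already arrived, and it is finished by the time it becomes current. Its parent $(i-1,q')$ is finished before it starts, since
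$$q'\beta_{i-1}-\beta_{i-1}/2\le(q-1)\beta_i.$$

For $i<r$, spend $\beta_i/4$ insertions on choosing primes and $\beta_i/4$ on trie updates. For $i=r$, do both at once. One insertion then makes at most $8\tau r\le\tau^2$ trie updates and spends $O(r^2\tau^3w)=O(\tau^5)$ time on primes.

*Lookups.* No inserted signature ends at a node that already exists. Indeed, the signatures of one block are distinct, other versions with the same $i$ have different version digits, and descendant versions are processed later.

Therefore, the set of keys whose inserted signatures end at or above a node is fixed when that node is created. This set has at most $r$ keys. The node stores a pointer to it as a sorted array, with the values.

To look up $x$, first compare it with $x_t$. Then find the locus of $\mathrm{sig}_{(r,t)}(x)$ and binary search its array. If $x$ belongs to the block of a current version $V$, then $\mathrm{sig}_V(x)$ is an inserted prefix of the query string, so $x$ is in that array. ∎

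Give each trie node an array of $\tau^4$ child pointers, and answer queries by walking down from the root. Lemma 5 then gives the **basic dictionary**, with cost at most $\tau^8$ and lookup time $O(r^2)$.

A dictionary has **order $k$** and base $\tau$ if it holds any number of keys below $\tau^{2^k}$ and has cost at most $\tau^{14}$. We will construct such dictionaries with a lookup bound $Q(k)$ independent of $\tau$ and $w$. For $k\le6$ we use the basic dictionary, so $Q(k)=O(1)$.

## 4. From tries to dictionaries of smaller order

Fix a base $\tau$ and put $M_j=\tau^{2^j}$.

**Lemma 6.** Let $5\le K\le w$, and let $\sigma=2^T$ with $T\ge1$. Suppose that dictionaries of orders up to $\sigma+4$ exist for every base. Suppose also that $\Lambda\ge1$ satisfies $Q(s+4)\le\Lambda s$ for $1\le s\le\sigma$.

Then a named trie receiving at most $M_K$ updates can be maintained at cost $\tau^{11}$, with query time
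$$O\big(\lceil K/\sigma\rceil\,(\log(L+1)+\sigma T^2\Lambda)\big).$$

The rest of this section proves the lemma.

### 4.1 The structure

Every node $v$ stores its child array, depth, weight and *level*
$$\mathrm{lev}(v)=\min\{j\ge4:\mathrm{wt}(v)\le M_j\}.$$
It also stores tables of pointers to two kinds of dictionaries. Both map names to trie nodes.

**Complete dictionaries.** While $\mathrm{wt}(v)\le M_4=\tau^{16}$, we keep a dictionary $E(v,d)$ of all descendants of $v$ at depth $d$, for each $d$. It is a basic dictionary with $r=17$, so lookups take constant time. These dictionaries cost $O(L^2\tau^8)=O(\tau^{10})$ per update.

**Heavy dictionaries.** Let $d>\mathrm{depth}(v)$ and $4\le j<i\le K$, with $i-j\le\sigma$. While $\mathrm{wt}(v)\le M_i$, we keep a dictionary $D(v,d,i,j)$ of some descendants of $v$ at depth $d$. It satisfies:

> **(H)** Every descendant of $v$ at depth $d$ with weight greater than $M_j$ is in $D(v,d,i,j)$.

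This dictionary has base $\rho=M_{j-4}$ and order $i-j+4$. It can therefore hold any number of keys below $\rho^{2^{i-j+4}}=M_i$.

Divide the updates through $v$ into rounds of $R=\rho^{14}$ updates. At the start of every round after the first, select the heaviest descendant at depth $d$ that has not been selected before, if there is one. Insert it in the background during the round, using $O(1)$ steps per update. A balanced search tree maintains the unselected descendants by weight.

Apply Lemma 3 with these descendants as cups. A node that is not yet in both copies of the dictionary has weight at most
$$Rw+R\le\rho^{16}=M_j.$$
This proves (H). At most $\mathrm{wt}(v)/R$ insertions have been started. So the capacity suffices, and the dictionary occupies $O(\mathrm{wt}(v))$ words.

One update touches $O(L^2K^2)$ heavy dictionaries and spends $O(w)$ time on each. Creating its new nodes costs $O(\tau^5)$. The total cost is $O(\tau^{10})\le\tau^{11}$. In particular, the cost does not grow with the depth of the recursion.

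### 4.2 Tests and steps

Fix a query string $X$, and let $X_d$ be its prefix of length $d$. Set $\mathrm{wt}(X_d)=0$ if $X_d$ is absent from the trie or $d>|X|$. Call a depth $d$ **$j$-light** if $\mathrm{wt}(X_d)\le M_j$.

The search keeps a global *finger* $v$, which is a trie node and a prefix of $X$. It starts at the root and only moves down, so its level never increases. Write $\mathrm{gap}(e)=e-\mathrm{depth}(v)$. If $e$ is $j$-light and $\mathrm{lev}(v)>j\ge4$, then $\mathrm{gap}(e)\ge1$.

**Test$(d,j)$** requires $d>\mathrm{depth}(v)$ and $4\le j<\mathrm{lev}(v)\le j+\sigma$. It looks up the name of $X_d$ in $D(v,d,\mathrm{lev}(v),j)$.

* On a *hit*, the finger moves to $X_d$.
* On a *miss*, $d$ is $j$-light by (H). A depth beyond $|X|$ counts as a miss.

A test takes $O(\Lambda(\mathrm{lev}(v)-j))$ time. If $\mathrm{lev}(v)=j+1$, it uses a dictionary of order 5 and takes $O(1)$ time.

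**Step$(a,e)$** requires that $\mathrm{lev}(v)=a+1$ and that $e$ is $a$-light. Let $g=\mathrm{gap}(e)$ on entry. The step either makes $\mathrm{lev}(v)\le a$, or returns an $a$-light depth with gap at most $\lceil g/u\rceil$.

Here $u=2$; Section 6 uses larger values. To implement the step, put $d=\mathrm{depth}(v)+\lceil g/2\rceil$ and run Test$(d,a)$. Return $d$ on a miss and $e$ on a hit. This takes constant time.

### 4.3 Speculative binary search

For $0\le t\le T$, put $b_t=2^t\lceil T\Lambda\rceil$. The procedure below requires that $a\ge4$, that $\mathrm{lev}(v)\le a+2^t$, that $e$ is $a$-light, and that $b$ is a positive multiple of $b_t$.

```
Narrow(a, t, e, b):
    if t = 0:
        while b > 0 and lev(v) > a:
            e := Step(a, e);  b := b - 1
        return e
    m := a + 2^(t-1)
    while b > 0 and lev(v) > m:
        e' := Narrow(m, t-1, e, b_t)            // speculate
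        if lev(v) > m and Test(e', a) misses:   // verify
            e := e';  b := b - b_t
    if b > 0:
        e := Narrow(a, t-1, e, b)
    return e
```

**Claim A.** Let $g=\mathrm{gap}(e)$ on entry. On return, either $\mathrm{lev}(v)\le a$, or the returned depth is $a$-light and has gap at most $\lceil g/u^b\rceil$.

*Proof.* Use induction on $t$. The case $t=0$ follows from the specification of Step.

Let $t>0$. The variable $e$ is $a$-light throughout the loop, hence also $m$-light, so the inner call is legal. Suppose $\mathrm{lev}(v)>m$ after that call. Then $e'$ is $m$-light, the gap has shrunk by a factor $u^{b_t}$ (rounding up), and the test is legal. A miss shows that $e'$ is $a$-light. A hit moves the finger to $X_{e'}$, whose level is at most $m$.

Thus every iteration has one of two outcomes:

* it *succeeds*, using $b_t$ units of $b$ and shrinking the gap by $u^{b_t}$;
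* it *fails*, bringing the level to at most $m$ and ending the loop.

Moving the finger never increases $\mathrm{gap}(e)$. If $b>0$ after the loop, then $\mathrm{lev}(v)\le a+2^{t-1}$. So the last call is legal and supplies the remaining shrinkage. The roundings compose because $\lceil\lceil g/x\rceil/y\rceil=\lceil g/(xy)\rceil$ for positive integers $x,y$. ∎

Repeatedly halving the range of levels $(a,a+2^t]$ gives its *dyadic ranges*, which include the range itself. A dyadic range of length at least 2 is *crossed* when the finger's level goes from above its midpoint to at most its midpoint. Each range is crossed at most once.

**Claim B.** For an absolute constant $C$, the call takes time at most $C(1+t/T)b$, plus a charge of $2Cb_s$ for each of its dyadic ranges of length $2^s\ge2$ that is crossed during the call.

*Proof.* Use induction on $t$. The case $t=0$ is immediate.

For $t>0$, a verification takes $O(\Lambda2^t)=O(b_t/T)$ time. Choose $C$ large enough. Then, apart from the charges of its inner call, one iteration takes time at most
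$$C\Big(1+\frac{t-1}{T}\Big)b_t+\frac{Cb_t}{2T}.$$
A successful iteration uses $b_t$ units of $b$. There is at most one failed iteration. It crosses $(a,a+2^t]$, and the charge $2Cb_t$ of this range pays for it.

Apart from its own charges, the last call costs at most $C(1+(t-1)/T)$ per remaining unit of $b$. The constant overhead is at most $Cb/(2T)$, since $b\ge T$. Summing proves the claim. No range is charged twice, since none is crossed twice. ∎

For $t=T$, all possible charges add up to
$$\sum_{s=1}^{T}2^{T-s}\cdot2Cb_s=O(\sigma T^2\Lambda).$$

### 4.4 Answering a query

While $\mathrm{lev}(v)>4$, run the following *phase*. Put $a=\max\{4,\mathrm{lev}(v)-\sigma\}$. Let $b$ be the least positive multiple of $b_T$ with $u^b\ge L+1$. Call Narrow$(a,T,L+1,b)$.

If the level still exceeds $a$, Claim A shows that depth $\mathrm{depth}(v)+1$ is $a$-light. Consult the child array of $v$. If $X$ does not continue to a child, then $v$ is the locus. Otherwise move to that child, whose level is at most $a$.

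By Claim B, a phase takes time
$$O(\log_u(L+1)+\sigma T^2\Lambda).\tag{1}$$
There are at most $\lceil K/\sigma\rceil$ phases. Once $\mathrm{lev}(v)=4$, binary search with the dictionaries $E(v,\cdot)$ finds the locus in $O(\log(L+1))$ time. This proves Lemma 6. ∎

## 5. Solving the recursion

**Proposition 7.** Let $16\le k_*<w$. For every base, there are dictionaries of all orders $k\le k_*$ with
$$Q(k)\le k\cdot2^{O(\sqrt{\log k_*\log\log k_*})}.$$

*Proof.* We construct them by induction on the order, for all bases at once. Put $f(x)=\max_{1\le s\le x}Q(s)/s$.

For $k\ge7$, apply Lemma 5 with $r=2^k$. Its trie has $\log L=O(k)$ and receives at most $\tau^{r+2}\le M_{k+1}$ updates. Implement the trie by Lemma 6, with $K=k+1$, a power of two $\sigma\ge2$ satisfying $\sigma+4<k$, and $\Lambda=5f(\sigma+4)$.

The resulting dictionary has cost $\tau^2\cdot\tau^{11}+O(\tau^5)\le\tau^{14}$, as required. Its lookup time satisfies
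$$Q(k)/k=O\big(k/\sigma+f(\sigma+4)\log^2\sigma\big).\tag{2}$$

Let $F=2^{\lceil\sqrt{\log k_*\log\log k_*}\rceil}$. For $7\le k\le8F$, take $\sigma=2$. Then (2) gives $f(k)=O(F)$.

For $k>8F$, let $\sigma$ be the largest power of two not exceeding $k/(2F)$. Then $\sigma\ge4$, $\sigma+4\le k/F$ and $k/\sigma<4F$. Hence, for an absolute constant $C'$,
$$f(k)\le C'\big(F+f(k/F)\log^2k_*\big).$$
At most $\log k_*/\log F$ iterations reach the range $k\le 8F$. Therefore
$$f(k_*)\le O(F)\cdot(2C'\log^2k_*)^{\log k_*/\log F}=2^{O(\sqrt{\log k_*\log\log k_*})}.$$
The parameters $\sigma$ and $b_t$ for all orders can be tabulated from this recurrence at initialization. ∎

## 6. Insert-only predecessor search

**Proposition 8.** For any capacity $N\le2^w$, there is an insert-only predecessor structure with cost $w^{O(1)}$ whose query time is the bound of Theorem 1 for $n=N$.

Store the keys in a binary trie of depth $w$, naming each prefix by its value. Link the leaves in sorted order, and let each node point to its smallest and largest leaf. The locus of $x$ then gives the predecessor of $x$ in constant time.

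Let $\tau$ be the least power of two that is at least $w$. Take $K=\kappa$, so that $M_K\ge N$, and let $\sigma$ be the least power of two that is at least $K$. A query then has one phase. Lemma 6 and Proposition 7 give query time $O(\lambda+\Phi(\kappa))$, which is all that Corollary 2(1) needs.

To improve the first term, we implement Step with a larger factor $u\le w$. We use parallel hashing, in the manner of [AHNR98, BF02].

**Lemma 9.** Let $H$ be a connected set of $z$ trie nodes with top node $v$. In time $(zw)^{O(u^2)}$ we can build a structure that answers the following query in $O(1)$ time. Given a word $x$ with prefix $v$ and an integer $1\le c\le w$, return the deepest prefix of $x$ in $H$ whose depth is $\mathrm{depth}(v)+ic$ for some $0\le i\le u$.

*Proof.* Treat each $c$ separately. Cut the bits after $v$ into chunks of length $c$, keeping at most $u$ complete chunks. Let $Y$ be the set of chunks that occur on paths in $H$, so $|Y|\le z$.

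Among the first $z^2w$ primes, some prime $P$ divides no difference of distinct elements of $Y$. Find it by trial, and put $\mu=\lceil\log P\rceil+2=O(\log(zw))$. If $c\le u\mu$, tabulate the answers for all sequences of chunks. There are at most $2^{u^2\mu}$ of them.

Otherwise put $A=\lfloor2^{2c}/P\rfloor$, and let $h(y)$ be the top $\mu$ bits of the $2c$-bit number $Ay\bmod2^{2c}$. For a chunk $y$,
$$0\le y/P-Ay/2^{2c}<2^{-c}\le1/(4P).$$
So for distinct $y\in Y$, the numbers $Ay/2^{2c}$ are more than $2^{-\mu}$ apart modulo 1. Thus $h$ is injective on $Y$.

All chunks of $x$ can be hashed in constant time. Split them into three groups by index modulo 3. Within a group the chunks start $3c$ bits apart, so one multiplication by $A$ and a mask compute all their hashes.

If the group has $s$ chunks, multiply the result by $\sum_{j<s}2^{j(3c-\mu)}$. Up to a common offset, copy $j$ of hash $i$ lands at position $3c(i+j)-j\mu$. These fields are disjoint because $s\mu\le3c$. Those with $i+j=s-1$ are contiguous and can be extracted together. All numbers involved have $O(w)$ bits.

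The hashes index a table with at most $2^{u\mu}$ entries. An entry holds the deepest node $v'\in H$ at a chunk boundary whose hashed chunks agree with those of the query. It also holds the ancestors of $v'$ at chunk boundaries.

The true answer also agrees with the query's hashes. By injectivity on $Y$, it is $v'$ or one of these ancestors. The longest common prefix of $x$ and $v'$, computed by (T2), identifies it. ∎

**Maintaining the sets $H$.** Choose an integer constant $\gamma\ge4$ such that, for $\theta\ge\tau$, collecting at most $3(w+1)\theta$ nodes and applying Lemma 9 takes at most $\theta^{\gamma u^2}$ steps. Put $W_1=\tau^{2\gamma u^2}$.

Once $\mathrm{wt}(v)$ reaches $W_1$, divide the updates through $v$ into rounds. For a round that starts at a weight in $[2^y,2^{y+1})$, put
$$\theta=2^{\lfloor y/(2\gamma u^2)\rfloor}\ge\tau,\qquad R=2^y/\theta\ge\theta^{\gamma u^2}.$$
The round lasts $R$ updates. During it, run a depth-first search from $v$ that enters a node exactly when its weight, at the moment of inspection, is at least $R$. Since $\mathrm{wt}(v)\le3\cdot2^y$ throughout, the resulting set $H$ has at most $3(w+1)\theta$ nodes. Then build the structure of Lemma 9. All of this takes $O(1)$ steps per update and $O(\mathrm{wt}(v))$ space in total.

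The result is used as $H(v)$ during the next round, which lasts at most $2R$ updates. In that period, every descendant of $v$ outside $H(v)$ has weight at most $4R$. The current weight $W$ of $v$ lies in $[2^y,2^{y+2}]$. Hence every such descendant has weight at most
$$4W/\theta\le W^{1-1/(16\gamma u^2)}.\tag{3}$$

**Small nodes.** Call $v$ *small* while $\mathrm{wt}(v)\le2W_1$. Every other node has a finished $H(v)$, and every node of level 4 is small.

A small node keeps its keys in a B-tree of fusion nodes. By (T2), this has cost $w^{O(1)}$ and search time $O(u^2)$. As soon as the finger is at a small node, we stop the trie search. The B-tree and the linked leaves then give the predecessor.

**The new step.**

```
Step(a, e):
    c := ceil(gap(e) / u)
    while lev(v) > a and gap(e) > c:
        move the finger to the node returned by H(v) for (x, c)
        if lev(v) > a and gap(e) > c:
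            d := depth(v) + c
            if Test(d, a) misses: return d
    return e
```

This meets the specification in Section 4.2. Each iteration takes constant time, and every iteration except possibly the last ends in a hit.

Consider an iteration that starts at $v_0$ and ends in a hit at depth $d$. We have $d<e\le\mathrm{depth}(v_0)+uc$. So $X_d$ lies at one of the first $u$ chunk boundaries, deeper than the node returned by $H(v_0)$. It is therefore outside $H(v_0)$.

By (3), each such hit multiplies the logarithm of the finger's weight by at most $1-1/(16\gamma u^2)$. Thus there are $O(u^2\kappa)$ such hits in the entire query. Apart from them, each step takes constant time, so (1) applies. The query time is
$$O\big(\lambda/\log u+u^2\kappa+\Phi(\kappa)\big).$$

Take $u=\max\{2,\lfloor(\lambda/\kappa)^{1/4}\rfloor\}$. Then $\log u=\Theta(\log(2+\lambda/\kappa))$, and
$$u^2\kappa\le4\kappa+\sqrt{\lambda\kappa}=O\big(\kappa+\lambda/\log(2+\lambda/\kappa)\big).$$
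This proves Proposition 8. ∎

## 7. Linear space, fast updates and deletions

We finish with bucketing, as in [Wil83], arranged to give worst-case bounds. First suppose that at most $N$ distinct keys are ever inserted, and allow $O(N)$ initialization time. A deleted key is kept and marked *dead*. Inserting it again makes it *live*.

Let $R=w^{c_0}$ for a sufficiently large constant $c_0$, and put $Z=2Rw$.

**Small sets.** A *small set* holds at most $4Z$ keys, each live or dead. It supports insertion, change of status, search among all keys, search among live keys, and reporting the median of all keys.

Use two structures (T1), one for all keys and one for the live keys. Keep a median pointer, which moves by at most one position per insertion. Every operation takes $O(\log\log w)$ time.

**Buckets.** The universe is partitioned into intervals called *buckets*. Initially there is one. The nonzero left endpoints are stored in the structure of Proposition 8, which we use to find the bucket of any word.

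Each bucket has its *own* small set. It may also have an *inherited* small set, shared with its sibling. Its keys are the keys of either set that lie in its interval. We maintain the invariant that a bucket is created with at most $2Z$ keys.

A new key goes into the bucket's own set. At the same time, the next two inherited keys in the interval are copied to the own set. Status changes are applied to both sets. After receiving $Z$ new keys, the bucket is *ripe*: its own set now contains all its keys. Its *excess* is the number of new keys it has received beyond the first $Z$.

**Splitting.** Divide the insertions of new keys into rounds of length $R$. At the start of a round, select a ripe bucket of greatest excess, if there is one, and read its median. During the round, insert this median as a new endpoint in the background. Until the round ends, the new endpoint refers to the old bucket.

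At the end of the round, replace the bucket by the two intervals on either side of the new endpoint. Both inherit the old bucket's own set and start with empty own sets.

By Lemma 3, a bucket has excess at most $Rw$ when it is selected. So it never holds more than $3Z+Rw+R\le4Z$ keys. Each of its halves starts with at most
$$(3Z+Rw)/2+1+R\le2Z$$
keys, which preserves the invariant.

There are at most $N/Z$ splits. The endpoint structure therefore takes $O(N)$ words. So do the small sets, each of which is given $O(\min\{N,Z\})$ words.

**Skipping dead keys.** Keep the buckets in order in an array of $O(1+N/Z)$ cells, using (T4). Use (T3) to store the positions of the buckets that contain a live key. Whether a bucket contains a live key can be determined with $O(1)$ small-set operations.

During the round of a split, first run (T4) incrementally on a private copy of the layout. Then apply the resulting moves to the public array, one per insertion. Perform the leftward moves from left to right, and then the rightward moves from right to left. This preserves the order at all times and leaves the new bucket's cell free.

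Each move also updates (T3), in $O(\kappa)$ time. The constant $c_0$ is chosen so that this work and the background insertion fit within one round.

**Queries.** Find the bucket of $x$ and search it for the largest live key at most $x$. If there is none, use (T3) to find the nearest earlier bucket with a live key, and return its largest live key.

Every operation thus takes one query of Proposition 8 and $O(\log\log w+\kappa)$ further time. This is within the bound of Theorem 1.

**Removing the capacity.** Use global rebuilding [Ove83]. Every $\Theta(n)$ updates, start a new instance with capacity $N=\Theta(n)$. Initialize it incrementally. Then copy the live keys in decreasing order, a constant number per update. An update to the part already copied is applied to both instances. Switch to the new instance when copying is complete.

At most two instances exist at once, and they can occupy the even and odd addresses respectively. The space is $O(n)$ and all time bounds remain worst-case. This proves Theorem 1. ∎
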